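\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}
\usepackage[a4paper,total={6in,9.5in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator\im{im}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dist{dist}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\db{\bar\partial}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}

\begin{document}

\title{Pluripotential theory in dimension four:\\ Kodaira and Lefschetz theorems for pseudoholomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
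\maketitle

\begin{abstract}
Let $(X,J,\omega)$ be a compact almost K\"ahler 4-manifold with $[\omega]$ integral. We prove that, for all large $k$, the class $k[\omega]$ is Poincar\'e dual to a smooth connected curve which is pseudoholomorphic for the given $J$ and passes through any prescribed finite set. We do not assume that $J$ is generic or that $b^+=1$. We then deduce the Lefschetz theorem on $(1,1)$ classes for these manifolds.

The proof uses a Hodge decomposition to correct the Harvey--Lawson operator $dd^\omega$. The correction turns the Cauchy--Riemann equation for sections of a line bundle, which is obstructed by the Nijenhuis tensor, into a nonlinear equation which can be solved exactly.
\end{abstract}

\section{Introduction}

The purpose of this paper is to construct closed pseudoholomorphic curves for a \emph{prescribed} almost complex structure. We show that two classical existence theorems for divisors, those of Kodaira and Lefschetz, hold in real dimension four without integrability.

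The main result is Theorem \ref{thm:main}. Corollaries \ref{cor:Lefschetz} and \ref{cor:generic} restate it in cohomological terms. The background and the method are as follows.

\paragraph{Divisors.}
Let $X$ be a compact K\"ahler surface whose K\"ahler class $[\omega]$ is integral. By the theorems of Kodaira and Bertini, every large multiple of $[\omega]$ is dual to a smooth complex curve. By the theorem of Lefschetz, every integral class of type $(1,1)$ is dual to a difference of curves. In both cases the curves are zero sets of holomorphic sections of line bundles.

\paragraph{Pseudoholomorphic curves.}
Now let $\omega$ be symplectic and let $J$ be a compatible almost complex structure. The equation $\db s=0$ then acquires an obstruction from the Nijenhuis tensor. In dimension four, however, $J$-holomorphic curves in the class $k[\omega]$ have large positive expected dimension. This leads to the following question.

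\begin{quote}
Let $(X,J,\omega)$ be a compact almost K\"ahler 4-manifold with $[\omega]$ integral. Do the large multiples of $[\omega]$ contain smooth $J$-holomorphic curves?
\end{quote}

There are two well-known partial answers.
\begin{itemize}
\item Donaldson \cite{Don} constructs symplectic surfaces dual to $k[\omega]$ whose tangent planes lie within $O(k^{-1/2})$ of complex lines. Each surface is pseudoholomorphic for a perturbation of $J$ which depends on that surface.
\item If $b^+=1$, Taubes' theorem \cite{Taubes} and the wall-crossing formula give $J$-holomorphic curves in these classes, see \cite{LiLiu}. They are embedded for generic $J$. For a given $J$ they may be singular, reducible or multiply covered. These curves underlie the results of \cite{TaubesTamed,LiZhang} on compatible symplectic forms.
\end{itemize}
If $b^+>1$, only finitely many classes have non-zero Gromov--Taubes invariant, so the second method gives nothing for large $k$. On the 4-torus and on the K3 surface, only the zero class has non-zero invariant. To our knowledge, it was not known whether an arbitrary almost K\"ahler structure with integral class on these two manifolds carries even one closed curve.

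\paragraph{Hodge decompositions and calibrated geometry.}
The form $\omega$ is a calibration, and its calibrated submanifolds are the $J$-holomorphic curves. Harvey and Lawson attach an operator $dd^\phi$ to any calibration $\phi$ \cite{HL1}. They also ask which classes are represented by calibrated cycles, in analogy with the Hodge conjecture \cite{HL0,HL2}. The question above is the four-dimensional symplectic case of theirs.

Pacini and Raffero \cite{PR} showed that global statements of K\"ahler geometry can survive in calibrated geometries which have no holomorphic functions; see \cite{DS} for the case of $\mathrm{Spin}(7)$. Their method has two ingredients:
\begin{enumerate}[(i)]
\item an operator with injective symbol yields a Hodge decomposition, whose only defect is a finite-dimensional space of harmonic forms;
\item splitting $d$ into types reveals an additional first order equation satisfied by the image of the operator, and this equation has to be made part of the system.
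\end{enumerate}
They obtain $\partial\db$ lemmata in this way, and they pass from coassociative submanifolds to classes of Bott--Chern type.

We go in the opposite direction, from classes to submanifolds. A Hodge decomposition as in (i) produces an operator $\A$ of order zero, from functions to 1-forms, such that $d(d^\omega f-\A f)$ has type $(1,1)$ for every $f$. We then replace $\db s=0$ by
\begin{equation}\label{eq:main}
E(s)\coloneqq \db s+i\,(\A\log|s|)^{0,1}\otimes s=0.
\end{equation}
This system is still overdetermined. However, there is an identity, resembling (ii) and valid for every transverse section, which bounds $\db E(s)$ pointwise by a multiple of $E(s)$. It is therefore enough to solve \eqref{eq:main} modulo the image of $\db^*$, and the remainder then vanishes.

\paragraph{Summary of results.}
Call a cohomology class \emph{of type $(1,1)$} if it contains a closed real $(1,1)$ form.

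\begin{thm*}
Let $(X,J,\omega)$ be a compact connected almost K\"ahler $4$-manifold with $[\omega]$ integral.
\begin{enumerate}
\item For all large $k$, the class $k[\omega]$ is Poincar\'e dual to a smooth, connected, embedded $J$-holomorphic curve $\Sigma_k$. The curves can be chosen through any given finite set, and $\frac1k[\Sigma_k]\to\omega$ as currents.
\item An integral class is dual to a difference of two such curves if and only if it has type $(1,1)$.
\end{enumerate}
\end{thm*}

For a generic compatible $J$, on any compact symplectic 4-manifold, it follows that smooth $J$-holomorphic curves generate $H_2(X;\Z)$. The existence statement fails in dimension six, and it fails for some irrational $[\omega]$; see Remark \ref{rem:sharp}.

\paragraph{Earlier work used in the proof.}
The linear theory of Section \ref{s:linear} is known, and we include the short proofs. The elliptic operator on anti-invariant forms is due to Lejmi \cite{Lejmi}, and its cohomological consequence to Dr\u{a}ghici, Li and Zhang \cite{DLZ}. The corrected operator is, up to conventions, the operator $\D^+_J$ of Tan, Wang, Zhou and Zhu \cite{TWZZ}. Treating the connection as an unknown is familiar from \cite{Taubes}. Our approximate solutions are those of Donaldson and Auroux \cite{Don,Aur}, and the spectral gap in Appendix \ref{s:app} is standard \cite{BU,MM}. The new ingredients are equation \eqref{eq:main}, the identity in Proposition \ref{prop:identity}, and the exact solution in Section \ref{s:existence}.

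\section{The $dd^\omega$ operator on almost K\"ahler 4-manifolds}\label{s:linear}

Throughout, $(X,J,\omega)$ is a compact connected almost K\"ahler 4-manifold without boundary, and $g=\omega(\cdot,J\cdot)$.

\subsection{Linear algebra}

The real 2-forms split as $\Lambda^{1,1}_\R\oplus\Lambda^-_J$, where $\Lambda^-_J$ consists of the real parts of $(0,2)$ forms. We write $\pi^-$ for the projection onto $\Lambda^-_J$ and $\Omega^-_J$ for its smooth sections. For a real 2-form, $\pi^-$ and the $(0,2)$ component determine each other.

The bundle of self-dual forms is $\R\omega\oplus\Lambda^-_J$. We write $d^+$ for the self-dual part of $d$ on 1-forms. A self-dual form $\sigma$ satisfies
\begin{equation}\label{eq:SD}
|\xi^\sharp\lrcorner\sigma|^2=\tfrac12|\xi|^2|\sigma|^2\quad(\xi\in T^*X),\qquad d^+d^*\sigma=\tfrac12\Delta\sigma.
\end{equation}

\subsection{The decomposition of $d$}

On $(0,q)$ forms, $\db$ denotes the $(0,q+1)$ component of $d$. On $(1,0)$ forms, the component
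\[
N\theta\coloneqq(d\theta)^{0,2}
\]
is algebraic; it is the Nijenhuis tensor, up to a constant. The $(0,2)$ part of $d^2f=0$ reads $\db\db f=-N\partial f$. The Harvey--Lawson operator of $\omega$ is $d^\omega f=\nabla f\lrcorner\omega=i(\db f-\partial f)$, so
\begin{equation}\label{eq:ddc}
(dd^\omega f)^{0,2}=-2i\,N\partial f.
\end{equation}
Thus $dd^\omega f$ need not have type $(1,1)$, but $\pi^-dd^\omega$ has order one.

In the same way, if $s$ is a section of a line bundle with a unitary connection whose curvature has type $(1,1)$, then
\begin{equation}\label{eq:dbsquare}
\db\db s=-N\partial s.
\end{equation}

\subsection{A Hodge decomposition}

Let $\cH^-_J$ be the space of closed forms in $\Omega^-_J$.

\begin{prop}\label{prop:Hodge}
The space $\cH^-_J$ is finite-dimensional, and there is an $L^2$-orthogonal decomposition
\[
\Omega^-_J=\im(\pi^-d)\oplus\cH^-_J.
\]
\end{prop}

\begin{proof}
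By \eqref{eq:SD}, the operator $d^*:\Omega^-_J\to\Omega^1$ has injective symbol. Its formal adjoint is $\pi^-d$, so $P\coloneqq\pi^-dd^*$ is elliptic and self-adjoint on $\Omega^-_J$. The kernel of $P$ consists of the coclosed forms. These forms are self-dual, so the kernel is $\cH^-_J$. Hence $\Omega^-_J=\im(P)\oplus\cH^-_J$. Finally, $\im(\pi^-d)$ contains $\im(P)$ and is orthogonal to $\cH^-_J$.
\end{proof}

\begin{definition}
Let $G$ be the Green operator of $P$. For a real function $f$, set
\[
\A f\coloneqq d^*G\,\pi^-dd^\omega f,\qquad \D f\coloneqq d(d^\omega f-\A f).
\]
\end{definition}

\begin{lem}\label{lem:A}
Let $1<p<\infty$. The operator $\A$ is bounded on $L^p$ and on $W^{1,p}$. There is an operator $T$ on functions, bounded on $L^p$, such that
\[
d^*\A f=0,\qquad d^+\A f=\pi^-dd^\omega f+(Tf)\,\omega.
\]
In particular $(d\A f)^{0,2}=-2iN\partial f$, and $\D f$ has type $(1,1)$.
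\end{lem}

\begin{proof}
The operator $G$ is pseudodifferential of order $-2$ and $\pi^-dd^\omega$ has order one. Thus $\sigma\coloneqq G\pi^-dd^\omega f$ depends on $f$ through an operator of order $-1$, and $\A$ has order zero. This gives the bounds on $\A$, and $d^*\A f=0$ is clear.

By Proposition \ref{prop:Hodge}, $\pi^-dd^\omega f$ is orthogonal to $\cH^-_J$. Therefore $\pi^-d\A f=P\sigma=\pi^-dd^\omega f$. By \eqref{eq:SD}, the remaining component of $d^+\A f$ is $(Tf)\omega$, where $Tf=\frac14\langle\Delta\sigma,\omega\rangle$. Since $\langle\sigma,\omega\rangle=0$, differentiating twice and using the Weitzenb\"ock formula shows that $\langle\Delta\sigma,\omega\rangle$ involves only $\sigma$ and $\nabla\sigma$. So $T$ has order zero. The identities extend from smooth $f$ to $f\in L^p$ by continuity.
\end{proof}

\subsection{Cohomology}

\begin{cor}\label{cor:11}
A class $c\in H^2(X;\R)$ has type $(1,1)$ if and only if $c\cdot[\sigma]=0$ for all $\sigma\in\cH^-_J$.
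\end{cor}

\begin{proof}
If $\gamma$ represents $c$, then $c\cdot[\sigma]=\langle\pi^-\gamma,\sigma\rangle_{L^2}$. This proves necessity. If all these products vanish, Proposition \ref{prop:Hodge} gives $\pi^-\gamma=\pi^-da$ for some 1-form $a$. Then $\gamma-da$ has type $(1,1)$.
\end{proof}

\section{A nonlinear Cauchy--Riemann equation}\label{s:CR}

Let $\cL$ be a Hermitian line bundle with a unitary connection of curvature $-2\pi i\,\Theta$, where $\Theta$ is a real $(1,1)$ form. A $C^1$ section $s$ is \emph{transverse} if $\nabla s$ is surjective at each zero of $s$. For such a section we use the notation
\[
u\coloneqq\log|s|,\qquad a\coloneqq\A u,\qquad E\coloneqq E(s)=\db s+i\,a^{0,1}\otimes s.
\]
Near a zero, the real and imaginary parts of $s$ belong to a system of $C^1$ coordinates. It follows that $u\in L^p\cap W^{1,q}$ for all $1<p<\infty$ and $1<q<2$. By Lemma \ref{lem:A}, the same holds for $a$.

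\subsection{The compatibility identity}

Equation \eqref{eq:dbsquare} shows why $\db s=0$ is obstructed: it forces $N\partial s=0$. The 1-form $a$ is chosen to cancel this term.

\begin{prop}\label{prop:identity}
Every transverse $C^1$ section satisfies, in the sense of distributions,
\[
\db E=-i\,a^{0,1}\wedge E+N\big(\overline{E/s}\big)\otimes s.
\]
In particular, $|\db E|\leq C(|a|+|N|)\,|E|$ almost everywhere, where $C$ is a universal constant.
\end{prop}

\begin{proof}
Since $a\in W^{1,q}$ and $s\in C^1$, the Leibniz rule applies. Together with \eqref{eq:dbsquare} it gives
\[
\db E=-N\partial s+i\,(\db a^{0,1})\otimes s-i\,a^{0,1}\wedge\db s.
\]
Each term on the right is integrable, so we may compute away from the zero set. We have $a^{0,1}\wedge\db s=a^{0,1}\wedge E$. By Lemma \ref{lem:A},
\[
\db a^{0,1}=(da)^{0,2}-Na^{1,0}=-2iN\partial u-Na^{1,0}.
\]
Substituting,
\[
\db E=-i\,a^{0,1}\wedge E+N\Big(2\partial u-\frac{\partial s}{s}-i\,a^{1,0}\Big)\otimes s.
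\]
The connection is unitary, so $2\partial u=\partial s/s+\overline{\db s/s}$. The expression in brackets is therefore $\overline{\db s/s}-ia^{1,0}=\overline{E/s}$.
\end{proof}

\begin{remark}
In \cite{PR}, the identity $\pi^2_{14}d^*dd^\varphi f=0$ supplies the equation needed to make the $G_2$ complex elliptic. Proposition \ref{prop:identity} has the same role here. It matters that the last term has size $|N||E|$, with no negative power of $|s|$.
\end{remark}

\subsection{The Poincar\'e--Lelong formula}

\begin{prop}\label{prop:PL}
Let $s$ be a transverse section of class $C^{1,1/2}$ with $E(s)=0$. Then $\Sigma\coloneqq s^{-1}(0)$ is a smooth embedded $J$-holomorphic curve, Poincar\'e dual to $c_1(\cL)$. As currents,
\begin{equation}\label{eq:PL}
[\Sigma]=\Theta+\frac1{2\pi}\,\D\log|s|.
\end{equation}
\end{prop}

\begin{proof}
The equation gives $|\db s|/|s|=|a^{0,1}|\in L^2$. The function $1/|s|$ is not square integrable near any point of $\Sigma$, and $\db s$ is continuous. So $\db s=0$ along $\Sigma$.

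At points of $\Sigma$ the map $\nabla s$ is thus complex linear. Its kernel $T\Sigma$ is $J$-invariant, and the complex orientation of $\Sigma$ agrees with its orientation as a zero set. The surface $\Sigma$ is $C^{1,1/2}$ and its induced complex structure is H\"older continuous, so it has isothermal coordinates. In these coordinates the inclusion is a $C^1$ pseudoholomorphic immersion. It is therefore smooth, by elliptic regularity \cite[Appendix B]{MS}.

For any transverse section, the residue formula gives $d\,\mathrm{Im}(\nabla s/s)=2\pi([\Sigma]-\Theta)$. When $E=0$, the form $\nabla s/s+ia$ has type $(1,0)$ and real part $du$. It therefore equals $du+i\,d^\omega u$. Hence $\mathrm{Im}(\nabla s/s)=d^\omega u-\A u$, which proves \eqref{eq:PL}.
\end{proof}

\section{Existence of pseudoholomorphic curves}\label{s:existence}

Assume now that $[\omega]$ lifts to $\ell\in H^2(X;\Z)$. Fix a class $c\in H^2(X;\Z)$ whose real image contains a closed $(1,1)$ form $\gamma$, and fix distinct points $x_1,\dots,x_m\in X$. Choose Hermitian line bundles $L$, $L'$ with Chern classes $\ell$, $c$ and unitary connections of curvature $-2\pi i\omega$, $-2\pi i\gamma$. Set
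\[
\cL_k\coloneqq L^k\otimes L',\qquad g_k\coloneqq kg.
\]

\noindent\textit{Notation.} Norms, balls and adjoints refer to $g_k$ unless $g$ is displayed. The integer $k$ is large, and constants $C$ do not depend on it. With this convention $|N|\leq Ck^{-1/2}$. We use the uniformly local Sobolev norms
\[
\|\chi\|_j\coloneqq\sup_{x\in X}\ \sum_{r\leq j}\|\nabla^r\chi\|_{L^8(B(x,1))}.
\]
The Sobolev embedding gives $\|\chi\|_{C^0}\leq C\|\chi\|_1$ and $\|\chi\|_{C^{1,1/2}}\leq C\|\chi\|_2$.

\subsection{Approximate solutions}

\begin{definition}
Smooth sections $s_k$ of $\cL_k$ are \emph{asymptotically holomorphic} if
\begin{equation}\label{eq:AH}
|s_k|+|\nabla s_k|+|\nabla^2s_k|\leq C,\qquad |\db s_k|+|\nabla\db s_k|\leq Ck^{-1/2}.
\end{equation}
They form a \emph{Donaldson sequence} if, in addition, there is $\eta>0$ independent of $k$ with the following property. Wherever $|s_k|<\eta$, the map $\nabla s_k$ has a right inverse of norm at most $1/\eta$.
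\end{definition}

\begin{thm}[Donaldson \cite{Don}, Auroux \cite{Aur}]\label{thm:DA}
For large $k$ the following hold.
\begin{enumerate}
\item The bundles $\cL_k$ admit a Donaldson sequence whose zero sets are connected.
\item For each $x\in X$ there are asymptotically holomorphic sections $\tau_k$ with $|\tau_k(x)|=1$, supported in balls about $x$ whose $g$-radius tends to zero.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:points}
The sequence in Theorem \ref{thm:DA}(1) can be chosen to vanish at $x_1,\dots,x_m$.
\end{lem}

\begin{proof}
We first show that every $x\in X$ lies at bounded distance from $s_k^{-1}(0)$. Where $0<|s_k|<\eta$ we have $\big|d|s_k|\big|\geq\eta$. Following the negative gradient of $|s_k|$, any point with $|s_k|<\eta$ is within distance $1$ of a zero. So if $B(x,\rho+1)$ contains no zeros, then $|s_k|\geq\eta$ on $B(x,\rho)$. On this ball, $\mathrm{Im}(\nabla s_k/s_k)$ is a primitive of $-2\pi(k\omega+\gamma)$ of norm at most $C/\eta$. Apply Stokes' theorem to the image under $\exp_x$ of a disc of radius $\rho$ in a complex line. For fixed $\rho$ and large $k$ this gives $\rho^2\leq C'\rho$, with $C'$ independent of $\rho$. Thus $\rho$ is bounded.

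We can therefore choose zeros $y_j$ of $s_k$ with $\dist_g(x_j,y_j)\leq Ck^{-1/2}$. Cut off linear functions in disjoint Darboux charts about the $x_j$. This gives a Hamiltonian whose time-one map $\phi_k$ sends each $x_j$ to $y_j$, and which is $O(k^{-1/2})$ in every $C^r(g)$ norm. The tensors $\phi_k^*g-g$ and $\phi_k^*J-J$ are then $O(k^{-1/2})$ in $C^2(g)$.

The Hamiltonian isotopy lifts to $L$, preserving the metric and the connection. Lift it to $L'$ by parallel transport; this changes the connection by a 1-form which is $O(k^{-1/2})$ in $C^2(g)$. The sections $\phi_k^*s_k$ therefore satisfy \eqref{eq:AH} and the transversality condition, with new constants. Their zero sets are connected and contain the $x_j$.
\end{proof}

We fix such a sequence $s_k$ from now on.

\subsection{Estimates for the potential}

The function $\log|s|$ is unbounded, but it enters equation \eqref{eq:main} only through the product $a\otimes s$. The next lemma shows that this product is small, together with its first derivative.

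\begin{lem}\label{lem:potential}
There is $\delta>0$ such that the following holds for large $k$. Let
\[
\B_k\coloneqq\{s\in C^1(X;\cL_k):\|s-s_k\|_{C^1}\leq\delta\}.
\]
Every $s\in\B_k$ is transverse and satisfies
\begin{equation}\label{eq:potential}
\|u\|_{L^{16}(X,g)}\leq C,\qquad \|a\|_0+\|a\otimes s\|_1\leq Ck^{-1/4}.
\end{equation}
For fixed $k$, the map $s\mapsto a\otimes s$ is continuous from $\B_k$ to $L^8$.
\end{lem}

\begin{proof}
On a ball $B=B(x,r)$ use normal coordinates and the radial trivialization of $\cL_k$, so that $s$ becomes a complex function. By \eqref{eq:AH}, on $B$ we have
\[
|s-s_k(x)|+|ds-\nabla s_k(x)|\leq C(r+\delta).
\]
Fix $r$ and $\delta$ so that the right side is at most $\eta/2$.

If $|s_k(x)|\geq\eta$, then $|s|\geq\eta/2$ on $B$. Otherwise there is a real 2-plane $\Pi$ on which $|\nabla_vs_k(x)|\geq\eta|v|$. In this case $ds$ is surjective on $B$, and
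\[
|s(y)-s(y')|\geq\tfrac\eta2\,|y-y'|\qquad\text{for }y,y'\in B\text{ with }y-y'\in\Pi.
\]
In both cases $s$ is transverse on $B$ and, by Fubini's theorem,
\[
\vol\big(B\cap\{|s|<t\}\big)\leq Ct^2\qquad\text{for all }t>0.
\]
Since also $|s|\leq C$, we obtain $\int_B|u|^{16}\leq C$. The manifold is covered by $O(k^2)$ such balls, and $\vol_g=k^{-2}\vol_{g_k}$. This proves the first estimate.

By Lemma \ref{lem:A}, $a$ and $Tu$ are bounded in $L^8(X,g)$. Passing from $g$ to $g_k$ multiplies the volume form by $k^2$, the norm of a 1-form by $k^{-1/2}$ and the norm of a 2-form by $k^{-1}$. Hence
\begin{equation}\label{eq:aL8}
\|a\|_{L^8(X)}\leq Ck^{-1/4},\qquad \|(Tu)\,\omega\|_{L^8(X)}\leq Ck^{-3/4}.
\end{equation}
Next, $|s|\,|du|\leq|\nabla s|\leq C$. So \eqref{eq:ddc} gives
\[
|s|\,|\pi^-dd^\omega u|\leq Ck^{-1/2}.
\]
Consider the operator $Q\coloneqq(d^*,d^+)$ on $\cL_k$-valued 1-forms, coupled to the connection. It is elliptic. By Lemma \ref{lem:A} and the Leibniz rule,
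\[
|Q(a\otimes s)|\leq C\big(|a|\,|\nabla s|+|s|\,|d^+a|\big)\leq C\big(|a|+k^{-1/2}+|(Tu)\,\omega|\big).
\]
By \eqref{eq:aL8}, both $\|Q(a\otimes s)\|_0$ and $\|a\otimes s\|_0$ are $O(k^{-1/4})$. Interior $L^8$ regularity for $Q$ is uniform in $k$, see Appendix \ref{s:app}. It gives $a\otimes s\in W^{1,8}$ and the second estimate.

Finally, let $s^{(n)}\to s$ in $\B_k$. Then $\log|s^{(n)}|\to\log|s|$ almost everywhere, and the sequence is bounded in $L^{16}$. It therefore converges in $L^8$. Continuity follows because $\A$ is bounded on $L^8$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $(X,J,\omega)$ be a compact connected almost K\"ahler $4$-manifold. Let $\ell\in H^2(X;\Z)$ be a lift of $[\omega]$, let $c\in H^2(X;\Z)$ have type $(1,1)$, and let $x_1,\dots,x_m\in X$.

For all sufficiently large $k$ there is a smooth, connected, embedded $J$-holomorphic curve $\Sigma_k$ which contains $x_1,\dots,x_m$ and is Poincar\'e dual to $k\ell+c$. Moreover, for every smooth $2$-form $\zeta$,
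\begin{equation}\label{eq:equi}
\Big|\int_{\Sigma_k}\zeta-k\int_X\omega\wedge\zeta\Big|\leq C\|\zeta\|_{C^2(g)},
\end{equation}
with $C$ independent of $k$ and $\zeta$.
\end{thm}

\begin{proof}
There are four steps.

\begin{enumerate}[1.]
\item We first relax equation \eqref{eq:main}. Consider the operator
\[
D:\Omega^0(\cL_k)\oplus\Omega^{0,2}(\cL_k)\to\Omega^{0,1}(\cL_k),\qquad D(t,\beta)=\db t+\db^*\beta.
\]
Proposition \ref{prop:inverse} provides a right inverse $R$ with $\|R\chi\|_2\leq C\|\chi\|_1$, whose first component vanishes at the points $x_j$. For $s\in\B_k$, define
\[
(t,\beta)\coloneqq-R\big(\db s_k+i\,a^{0,1}\otimes s\big),\qquad \mathcal F(s)\coloneqq s_k+t.
\]
A fixed point of $\mathcal F$ vanishes at the $x_j$ and satisfies
\begin{equation}\label{eq:relaxed}
E(s)=-\db^*\beta.
\end{equation}

\item We show that a fixed point exists. By \eqref{eq:AH} and \eqref{eq:potential},
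\[
\|t\|_{C^{1,1/2}}\leq C\|(t,\beta)\|_2\leq Ck^{-1/4}.
\]
Fix $k$ so large that this is less than $\delta$. Then $\mathcal F$ maps the closed convex set $\B_k$ into a subset of $\B_k$ which is compact in $C^1$.

The map $s\mapsto a\otimes s$ is continuous into $L^8$, and $R$ is continuous from $L^8$ to $W^{1,8}\subset C^0$. So $\mathcal F$ is continuous into $C^0$. Its image lies in a $C^1$-compact set, so it is continuous into $C^1$. Schauder's theorem gives a fixed point $s$. Both $s$ and $\beta$ belong to $W^{2,8}$.

\item We now prove that $E=E(s)$ vanishes. Since $\beta$ has type $(0,2)$, we have $\db\beta=0$. Lemma \ref{lem:gap} and \eqref{eq:relaxed} then give
\begin{equation}\label{eq:beta}
\|\beta\|_{W^{1,2}}\leq C\|\db^*\beta\|_{L^2}=C\|E\|_{L^2}.
\end{equation}
On the other hand, by \eqref{eq:relaxed} and Proposition \ref{prop:identity},
\[
\|E\|_{L^2}^2=-\langle\db E,\beta\rangle_{L^2}
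\leq C\|E\|_{L^2}\Big(\big\||a|\,|\beta|\big\|_{L^2}+k^{-1/2}\|\beta\|_{L^2}\Big).
\]
Cover $X$ by unit balls $B$ with bounded overlap. H\"older's inequality and the embedding $W^{1,2}(B)\subset L^4(B)$ yield
\[
\big\||a|\,|\beta|\big\|_{L^2}^2\leq\sum_B\|a\|_{L^4(B)}^2\|\beta\|_{L^4(B)}^2\leq C\|a\|_0^2\,\|\beta\|_{W^{1,2}}^2.
\]
Using \eqref{eq:potential} and \eqref{eq:beta}, we conclude that
\[
\|E\|_{L^2}^2\leq Ck^{-1/4}\|E\|_{L^2}^2.
\]
For large $k$ this forces $E=0$.

\item By Proposition \ref{prop:PL}, $\Sigma_k\coloneqq s^{-1}(0)$ is a smooth embedded $J$-holomorphic curve dual to $c_1(\cL_k)=k\ell+c$. It contains the $x_j$. The segment from $s_k$ to $s$ lies in $\B_k$, so it consists of transverse sections. The number of components of the zero set is constant along this segment, and thus $\Sigma_k$ is connected.

Finally, integrating \eqref{eq:PL} by parts gives
\[
\Big|\int_{\Sigma_k}\zeta-\int_X(k\omega+\gamma)\wedge\zeta\Big|
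\leq C\big(\|u\|_{L^1(g)}+\|a\|_{L^1(g)}\big)\|\zeta\|_{C^2(g)}.
\]
The two $L^1$ norms are bounded, by \eqref{eq:potential} and Lemma \ref{lem:A}. This proves \eqref{eq:equi}.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}
The proof applies to any Donaldson sequence, and it changes the section by $O(k^{-1/4})$ in $C^1$. So, in dimension four, Donaldson's surfaces can be made pseudoholomorphic by moving the surface and keeping $J$ fixed.
\end{remark}

\section{Curves and cohomology}\label{s:classes}

We can now describe the classes of pseudoholomorphic curves in terms of the Hodge decomposition of Section \ref{s:linear}.

\begin{cor}[Lefschetz theorem on $(1,1)$ classes]\label{cor:Lefschetz}
Let $(X,J)$ be a compact connected almost complex $4$-manifold which admits a compatible symplectic form with rational class. For $c\in H^2(X;\Z)$, the following are equivalent:
\begin{enumerate}[(i)]
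\item $c$ has type $(1,1)$;
\item $c\cdot[\sigma]=0$ for every $\sigma\in\cH^-_J$;
\item $c$ is dual to an integer combination of closed $J$-holomorphic curves;
\item $c$ is dual to the difference of two smooth, connected, embedded $J$-holomorphic curves.
\end{enumerate}
\end{cor}

\begin{proof}
Conditions (i) and (ii) are equivalent by Corollary \ref{cor:11}. Clearly (iv) implies (iii). Forms in $\Lambda^-_J$ vanish on complex lines, so (iii) implies (ii). To pass from (i) to (iv), rescale the symplectic form so that its class is integral. Then apply Theorem \ref{thm:main} to $c$ and to $0$, with the same $k$.
\end{proof}

When the harmonic obstruction is absent, no rationality assumption is needed.

\begin{cor}\label{cor:generic}
Let $(X,J,\omega)$ be a compact connected almost K\"ahler $4$-manifold with $\cH^-_J=0$. Then:
\begin{enumerate}
\item smooth $J$-holomorphic curves generate $H_2(X;\Z)$;
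\item every finite subset of $X$ lies on a smooth connected $J$-holomorphic curve;
\item every smooth, closed, semipositive $(1,1)$ form is a weak limit of positive multiples of such curves.
\end{enumerate}
\end{cor}

\begin{proof}
By Corollary \ref{cor:11}, there are closed $(1,1)$ forms $\gamma_1,\dots,\gamma_b$ whose classes form a basis of $H^2(X;\R)$. Let $\omega'$ be any compatible symplectic form. For small $t\in\R^b$, the form $\omega'+\sum t_j\gamma_j$ is compatible, and its class is rational for a dense set of $t$. Statements 1 and 2 now follow from Corollary \ref{cor:Lefschetz} and Theorem \ref{thm:main}. For statement 3, let $\gamma$ be the given form. Take $\omega'=\gamma+\varepsilon\omega$, use \eqref{eq:equi}, and let $t$ and $\varepsilon$ tend to zero.
\end{proof}

On any compact symplectic 4-manifold, $\cH^-_J=0$ holds for generic compatible $J$ \cite{TWZ}.

\begin{remark}\label{rem:sharp}
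The hypotheses of Theorem \ref{thm:main} cannot simply be dropped. A very general complex 2-torus is K\"ahler and contains no curves, so some rationality is needed. The dimension is also essential. On a smooth sextic in $\C\mathbb P^4$ we have $c_1=-[\omega]$. Simple curves of any genus in a class $A$ then have expected dimension $2c_1(A)<0$. For generic compatible $J$ this manifold contains no closed pseudoholomorphic curves.
\end{remark}

\appendix

\section{Appendix: Uniform estimates}\label{s:app}

This appendix proves the linear estimates used in Section \ref{s:existence}, with the notation introduced there.

On balls of $g_k$-radius $2$, use normal coordinates and radial trivializations. The metric, $J$ and the connection of $\cL_k$ are then bounded in every $C^r$ norm, independently of $k$ and of the centre. Sobolev inequalities and interior elliptic estimates on these balls therefore have uniform constants. Also, a ball of radius $\rho$ can be covered by $C(1+\rho)^4$ unit balls.

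\begin{lem}\label{lem:gap}
For large $k$, every $\psi\in\Omega^{0,q}(\cL_k)$ with $q=1,2$ satisfies
\[
\|\psi\|_{L^2}^2+\|\nabla\psi\|_{L^2}^2\leq C\big(\|\db\psi\|_{L^2}^2+\|\db^*\psi\|_{L^2}^2\big).
\]
\end{lem}

\begin{proof}
This is the usual Bochner--Kodaira estimate, compare \cite{BU,MM}. Use the canonical Hermitian connection of $X$. With respect to $g_k$, its torsion is $O(k^{-1/2})$ and its curvature is $O(k^{-1})$. Let $Z_1,Z_2$ be a unitary frame of $T^{1,0}X$, with dual frame $\theta^1,\theta^2$. Up to algebraic terms of size $O(k^{-1/2})$,
\[
\db=\sum_j\bar\theta^j\wedge\nabla_{\bar Z_j},\qquad \db^*=-\sum_j\bar Z_j\lrcorner\,\nabla_{Z_j}.
\]
The curvature $F$ of $\cL_k$ satisfies $F(Z_j,\bar Z_l)=2\pi\delta_{jl}+O(k^{-1})$. Write $\approx$ for equality up to an error bounded by $Ck^{-1/2}(\|\psi\|_{L^2}^2+\|\nabla\psi\|_{L^2}^2)$. Integrating by parts and commuting derivatives gives
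\begin{align*}
\|\db\psi\|_{L^2}^2+\|\db^*\psi\|_{L^2}^2&\approx\|\nabla^{0,1}\psi\|_{L^2}^2+2\pi q\|\psi\|_{L^2}^2,\\
\|\nabla^{1,0}\psi\|_{L^2}^2&\approx\|\nabla^{0,1}\psi\|_{L^2}^2+4\pi\|\psi\|_{L^2}^2.
\end{align*}
Since $q\geq1$, the first line controls $\psi$ and $\nabla^{0,1}\psi$. The second then controls $\nabla^{1,0}\psi$. For large $k$ the errors can be absorbed.
\end{proof}

\begin{prop}\label{prop:inverse}
For large $k$, the operator $D(t,\beta)=\db t+\db^*\beta$ has a linear right inverse $R$, continuous from $L^8$ to $W^{1,8}$, such that:
\begin{enumerate}
\item $\|R\chi\|_2\leq C\|\chi\|_1$ for all $\chi\in W^{1,8}$;
\item the first component of $R\chi$ vanishes at $x_1,\dots,x_m$.
\end{enumerate}
\end{prop}

\begin{proof}
The adjoint is $D^*\psi=(\db^*\psi,\db\psi)$. The operator $DD^*$ is elliptic and self-adjoint, and it is invertible by Lemma \ref{lem:gap}. Set $R_0\coloneqq D^*(DD^*)^{-1}$. This right inverse is continuous from $L^8$ to $W^{1,8}$.

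We check statement 1 for $R_0$. Let $DD^*\psi=\chi$, fix $x\in X$, and put $w=e^{-\varepsilon\dist(x,\cdot)}$. Then $|dw|\leq\varepsilon w$ almost everywhere, and
\[
\|D^*(w\psi)\|_{L^2}^2=\mathrm{Re}\,\langle\chi,w^2\psi\rangle_{L^2}+\|[D^*,w]\psi\|_{L^2}^2.
\]
Lemma \ref{lem:gap}, applied to $w\psi$, gives
\[
\|w\psi\|_{L^2}^2\leq C\|w\chi\|_{L^2}\|w\psi\|_{L^2}+C\varepsilon^2\|w\psi\|_{L^2}^2.
\]
Fix $\varepsilon$ small, independently of $k$. Then $\|w\psi\|_{L^2}\leq C\|w\chi\|_{L^2}$. The polynomial bound on covering numbers gives $\|w\chi\|_{L^2}\leq C\|\chi\|_0$. By the interior estimate for $DD^*$,
\[
\|\psi\|_{W^{3,8}(B(x,1))}\leq C\big(\|\chi\|_{W^{1,8}(B(x,2))}+\|\psi\|_{L^2(B(x,2))}\big)\leq C\|\chi\|_1.
\]
As $x$ was arbitrary, $\|R_0\chi\|_2\leq C\|\chi\|_1$.

It remains to arrange statement 2. Let $\tau_j$ be the section given by Theorem \ref{thm:DA}(2) at $x_j$. For large $k$ these sections have disjoint supports. Set
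\[
\kappa_j\coloneqq(\tau_j,0)-R_0\,\db\tau_j\in\ker D.
\]
By \eqref{eq:AH}, we have $\|\kappa_j\|_2\leq C$ and $\|\kappa_j-(\tau_j,0)\|_{C^0}\leq Ck^{-1/2}$. Use $\tau_l(x_l)$ as a basis of the fibre at $x_l$. The matrix of the values at the $x_l$ of the first components of the $\kappa_j$ is then $\mathrm{Id}+O(k^{-1/2})$. So there are unique numbers $\lambda_j(\chi)$ for which the first component of
\[
R\chi\coloneqq R_0\chi-\sum_j\lambda_j(\chi)\,\kappa_j
\]
vanishes at every $x_l$. They are linear in $\chi$ and bounded by $C\|R_0\chi\|_{C^0}$. Thus $R$ has all the required properties.
\end{proof}

\end{document}
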